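\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\TP}{{\mathbb{TP}}}
\newcommand{\f}{{\mathfrak f}}
\DeclareMathOperator{\rot}{rot}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\begin{document}
\title[Kodaira classification of tropical surfaces]{A K\"ahler criterion and a Kodaira classification for compact tropical surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A compact complex surface is K\"ahler exactly when $h^{1,0}=h^{0,1}$. We prove the same criterion for every compact non-singular tropical surface, with no assumption of rationality or realisability, and we classify the surfaces which are not K\"ahler. Up to double covers they are the tropical Hopf, Inoue and Kodaira surfaces, the principal elliptic fibrations with non-zero Euler number, and a further family of elliptic surfaces modelled on Baumslag--Solitar groups.
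\end{abstract}

\maketitle

\section{Introduction}

The groups $H_{p,q}(X)$ of Itenberg, Katzarkov, Mikhalkin and Zharkov \cite{IKMZ} attach Hodge numbers $h_{p,q}(X)$ to every compact tropical manifold. When $X$ is the tropical limit of a family of complex projective varieties, these are the Hodge numbers of a general member. A tropical manifold need not be such a limit, and one would like to know how much of Hodge theory holds for it nonetheless.

For floor decomposed surfaces in $\TP^3$, Shaw \cite{Sha1} found that the intersection form on $H_{1,1}(X)$ has $1+b_2(X)$ positive eigenvalues, and asked whether the classical Hodge index theorem survives on the tropical $1$-cycles of a non-singular surface. Cartwright \cite{Car} proved, for tropical complexes, that the form on divisors has at most one positive eigenvalue. He observed that there may be none, and proposed the existence of a divisor of positive square as an analogue of the K\"ahler hypothesis. Amini and Piquerez \cite{AP} established hard Lefschetz and the Hodge--Riemann relations in the presence of a K\"ahler form, and K\"ahler forms with strictly convex potentials underlie the Monge--Amp\`ere theory of \cite{APW}. Some hypothesis of this kind is needed, as the tropical Hopf manifolds of \cite{RS} show. This leaves the problem of deciding which tropical manifolds are K\"ahler and describing the others. For complex surfaces the first half of the problem has a well-known answer.

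\begin{thm}[Kodaira, Miyaoka \cite{Miy}, Siu \cite{Siu}; see also \cite{Buc}, \cite{Lam}]
A compact complex surface is K\"ahler if and only if $h^{1,0}=h^{0,1}$.
\end{thm}

We solve both halves for tropical surfaces. Throughout, a tropical surface is compact, connected and non-singular, with normal crossing boundary. Its local matroids and its edge lengths are arbitrary. It is K\"ahler if it carries strictly convex local functions which differ by affine functions.

\begin{thm}\label{thm:kahler}
For a tropical surface $X$ the following are equivalent:
\begin{enumerate}
\item $X$ is K\"ahler;
\item $X$ carries a real divisor of positive self-intersection;
\item $h_{1,0}(X)=h_{0,1}(X)$.
\end{enumerate}
If they fail, then $h_{1,0}(X)=h_{0,1}(X)-1$.
\end{thm}

Let $S(X)$ be the locus along which three or more sheets of $X$ meet. A vertex of $X$ is a point whose local model is the fan of a connected matroid of rank $3$.

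\begin{thm}\label{thm:class}
A tropical surface $X$ belongs to exactly one of the following classes.
\begin{enumerate}
\item[(I)] $X$ has a vertex. Then $X$ is K\"ahler.
\item[(II)] $S(X)$ is a non-empty disjoint union of copies of $\TP^1$, and $X$ is ruled over a graph. Then $X$ is K\"ahler.
\item[(III)] $S(X)$ is a non-empty disjoint union of circles, and $X$ is fibred by circles over a graph. Then $X$ fails to be K\"ahler if and only if it is of Baumslag--Solitar type, or is principal with non-zero Euler number.
\item[(IV)] $S(X)$ is empty. Then $X$, or its orientable double cover, is
\begin{enumerate}
\item a toric surface, a ruled surface over a circle, or the quotient of $\R^2$ by a lattice of translations, and $X$ is K\"ahler; or
\item a Kodaira, Hopf, parabolic Inoue or hyperbolic Inoue surface, and $X$ is not K\"ahler.
\end{enumerate}
\end{enumerate}
\end{thm}

The terms used here are defined in Section \ref{sec:class}. The surfaces in (IV.b) are explicit compactified quotients of a plane or half-plane, and they are named after their complex counterparts. Surfaces of Baumslag--Solitar type behave like no complex elliptic surface: transporting a fibre around a loop in the base can multiply its class by a rational number other than $\pm1$. Theorem \ref{thm:class} shows that the topology of $X$ usually forces it to be K\"ahler.

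\begin{corollary}\label{cor:top}
If a tropical surface is not K\"ahler, then its Euler characteristic is zero and its fundamental group is that of a finite graph of infinite cyclic groups. Every group $\langle a,t\mid ta^mt^{-1}=a^n\rangle$ with $0<m<n$ occurs.
\end{corollary}

The classification is of logarithmic type, in that it is governed by $K_X+\partial X$. Class (I) plays the role of the surfaces of log general type, and we do not subdivide it. The closed surfaces of class (IV) were classified earlier, as bases of Lagrangian fibrations \cite{Mis}, \cite{Sep}, \cite{Koz}.

Section \ref{sec:prelim} contains the definitions and the local theory. Section \ref{sec:form} proves the implications (1)$\Rightarrow$(2)$\Rightarrow$(3) of Theorem \ref{thm:kahler}. It adapts Cartwright's index theorem to real slopes and to surfaces with boundary. The converse is the main point. In Section \ref{sec:faces} we cut $X$ along the non-linear locus of a convex divisor and determine the possible pieces by means of the Milnor--Wood inequality. Section \ref{sec:class} reassembles the pieces and proves both theorems.

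\section{Preliminaries}\label{sec:prelim}

\subsection{Tropical surfaces}
Let $\T=[-\infty,\infty)$. For $k\geq2$ let $L_k\subset\R^k/\R(1,\dots,1)$ be the union of the $k$ coordinate rays. On $L_k\times\R$ and $L_k\times\T$ we write $r$ for the lattice distance to the centre of $L_k$ and $x$ for the second coordinate. The line $r=0$ is the central line.

Let $M$ be a simple matroid of rank $3$ on a set $E$. Denote by $u_i\in\R^E/\R(1,\dots,1)$ the images of the basis vectors, and put $u_I=\sum_{i\in I}u_i$. The fan $P_M$ is the union of the unimodular cones spanned by $u_i$ and $u_I$, where $I$ is a flat of rank $2$ and $i\in I$. If $M$ is disconnected then $P_M\cong L_k\times\R$ for some $k$.

\begin{definition}
A \textbf{tropical surface} is a compact connected Hausdorff space $X$ with an atlas whose charts are open subsets of spaces $P_M$, $L_k\times\T$ or $\T^2$, and whose coordinate changes are integer affine. The origin of a chart $P_M$ with $M$ connected is a \textbf{vertex} of $X$.
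\end{definition}

See \cite{MZ} and \cite{Sha2} for background. The points with a coordinate equal to $-\infty$ form the boundary $\partial X$, and we put $X^o=X\setminus\partial X$. Each branch of $\partial X$ has a \textbf{normal}, the primitive vector in the direction in which its coordinate tends to $-\infty$. The set $S(X)$ consists of the vertices and the central lines of the charts with $k\geq3$.

\subsection{Potentials}
A continuous real-valued function on an open subset of $X$ is \textbf{affine} if it is locally the restriction of an affine function with real coefficients. It is \textbf{piecewise affine} if it is locally affine on each of finitely many polyhedral pieces, of arbitrary slopes. In both cases we require that near a point of $\partial X$ it does not depend on the coordinates which are infinite at that point.

A \textbf{$1$-form} is a collection of local affine functions up to additive constants. The space of $1$-forms on $X$ is dual to $H_{1,0}(X)\otimes\R$, so it has dimension $h_{1,0}(X)$. The number $h_{0,1}(X)$ is the first Betti number. Local piecewise affine functions up to additive constants define a \textbf{piecewise $1$-form}.

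\begin{definition}
A \textbf{potential} is a section of the sheaf of continuous functions modulo affine functions. It is \textbf{convex} at $p$ if it has a representative near $p$ which is non-negative and vanishes at $p$. It is \textbf{strictly convex} at $p$ if this representative can be chosen to vanish only at $p$. The surface $X$ is \textbf{K\"ahler} if it has a potential which is strictly convex at every point.
\end{definition}

This pointwise form of strict convexity is the one used in \cite{APW}. On a convex subset of a plane, convexity at every point is ordinary convexity. If $\varphi$ is a potential and $g_1,g_2$ are functions such that both $\varphi+g_i$ are convex, then so is $\varphi+\max(g_1,g_2)$. The same holds for strict convexity. We shall often patch potentials in this way, following Richberg \cite{Ric}.

A potential with piecewise affine representatives is a \textbf{real divisor}. When the slopes are integers it is a tropical Cartier divisor transverse to the boundary. A piecewise $1$-form determines a real divisor. A \textbf{peak} of a convex real divisor is a point of $X^o$ where it is strictly convex.

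\begin{lemma}\label{lem:approx}
A K\"ahler surface carries a convex real divisor with a peak.
\end{lemma}

\begin{proof}
Let $\varphi$ be strictly convex. For each $p$ choose a representative $\varphi_p\geq0$ on a compact neighbourhood $U_p$ which vanishes only at $p$. Choose $\epsilon_p>0$ smaller than its minimum on the frontier of $U_p$. Fix $p_0\in X^o\setminus S(X)$, take $U_{p_0}$ to be a convex disc, and let no other $U_p$ contain $p_0$. Finitely many of the sets $\{\varphi_p<\epsilon_p\}$ cover $X$. Using only these, put
$$\psi=\varphi+\max_p(\epsilon_p-\varphi_p),$$
where each term is taken on $U_p$. The maximum is positive, while each term is negative near the frontier of its domain. So $\psi$ is locally a maximum of finitely many affine functions. The term of $p_0$ attains the maximum on a compact convex polygon in the interior of $U_{p_0}$, and each corner of this polygon is a peak.
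\end{proof}

Every chart has a smooth strictly convex function, namely the sum of the squares of the real coordinates and the exponentials of the $\T$-coordinates. Adding small multiples of these to the terms above and taking a regularised maximum gives a smooth strictly convex potential. Thus it makes no difference whether K\"ahler potentials are required to be continuous or smooth.

\subsection{Intersection of real divisors}
Let $\Sigma$ be a simplicial fan with support $P_M$, whose rays need not be rational, and choose a generator $u_\rho$ of each ray. For adjacent rays put $A_{\rho\rho'}=|\det(u_\rho,u_{\rho'})|$, computed in the lattice of their plane. The balancing condition reads $\sum_{\rho'}u_{\rho'}/A_{\rho\rho'}=\lambda_\rho u_\rho$ for some $\lambda_\rho\in\R$. For functions $f,g$ which are linear on the cones of $\Sigma$, define
$$w_\rho(f)=\sum_{\rho'}\frac{f(u_{\rho'})}{A_{\rho\rho'}}-\lambda_\rho f(u_\rho),\qquad (f,g)=\sum_\rho w_\rho(f)\,g(u_\rho).$$
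The weight $w_\rho(f)$ vanishes exactly when $f$ is affine near the interior points of $\rho$. The pairing is symmetric and independent of the generators. Let $N(\Sigma)$ be the space of such functions modulo linear functions. The next lemma is the local Hodge index theorem; compare \cite{Car}, \cite{AHK}.

\begin{lemma}\label{lem:local}
The pairing is unchanged by refinement of $\Sigma$. On $N(\Sigma)$ it is non-degenerate with one positive eigenvalue. There is $h\in N(\Sigma)$ with $(h,h)>0$ and $w_\rho(h)>0$ for all $\rho$.
\end{lemma}

\begin{proof}
Take $h(u_\rho)=\|u_\rho\|$ for a Euclidean norm. The triangle inequality gives $w_\rho(h)>0$, and hence $(h,h)>0$.

Let $e_\rho$ be the function equal to $1$ on $u_\rho$ and $0$ on the other generators. Suppose a ray $\rho$ is inserted in a two-dimensional cone. The old functions keep their weights and have weight zero on $\rho$, so their pairings are unchanged and they are orthogonal to $e_\rho$. Moreover $(e_\rho,e_\rho)=-\lambda_\rho<0$.

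For the fan with generators $u_i,u_I$, the functions $e_I$ are pairwise orthogonal and have square $-1$. They span a subspace of codimension one in $N(\Sigma)$. As $(h,h)>0$, the lemma holds for this fan and all its refinements. For an arbitrary $\Sigma$, the space $N(\Sigma)$ embeds in that of a common refinement and contains a vector of positive square, so the lemma holds for it too.
\end{proof}

The intersection number of two real divisors is $\varphi.\psi=\sum_{p\in X^o}(\varphi,\psi)_p$. Only finitely many terms are non-zero, and for integer slopes this is the usual product of tropical $1$-cycles. A real divisor is \textbf{numerically trivial} if it is orthogonal to all real divisors. A convex divisor has non-negative weights, so using non-negative representatives we obtain
\begin{equation}\label{eq:peak}
\psi.\psi>0\quad\text{for every convex real divisor $\psi$ with a peak.}
\end{equation}

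\subsection{The log canonical divisor}

\begin{lemma}\label{lem:kappa}
There is a convex real divisor $\kappa$ which is represented by $\frac{k-2}{k}r$ in the charts $L_k\times\R$ and $L_k\times\T$, is zero off $S(X)$, and has a peak at each vertex.
\end{lemma}

\begin{proof}
Let $M$ be the matroid of a vertex, and let $b\in\R^E$ be the average of the indicator vectors of its bases. Put $b(I)=\sum_{i\in I}b_i$, so that $b(E)=3$, and define
$$\kappa(u_i)=1-b_i,\qquad \kappa(u_I)=2-b(I).$$
These numbers are positive, because a flat which meets every basis in a set of full rank is a separator. If $i$ lies in $k$ flats of rank $2$, then $\sum_{I\ni i}u_I=(k-1)u_i$, and the weight of $\kappa$ on $u_i$ is
$$2k-3-(k-1)b_i-(k-1)(1-b_i)=k-2.$$
The weight on $u_I$ is $|I|-2$. So along a ray where $k$ sheets meet, $\kappa$ has the same weight as $\frac{k-2}{k}r$. The local functions therefore differ by affine functions.
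\end{proof}

\section{Tropical $(1,0)$-homology and the intersection form}\label{sec:form}

Given finitely many real divisors or piecewise $1$-forms, we can subdivide $X$ into cells on which they are affine, and which are triangles, half-strips $[v,v']+[0,\infty]u$ or quadrants $v+[0,\infty]u+[0,\infty]u'$. Here $u,u'$ are normals. Indeed, the $\T$-coordinates along a boundary curve differ by affine functions, so they agree after adding piecewise affine functions to them. A low sublevel set is then a union of half-strips and quadrants, and what remains is a compact polyhedron. The bounded cells form a simplicial complex $X_f$ onto which $X$ retracts. We call its $0$-cells nodes.

At a node $v$ we have a fan, generated by the vectors $v'-v$ and the normals $u$. Write $N_v$ for the corresponding space and $w_{vv'}$ for the weight on $v'-v$. Two functions on the stars of adjacent nodes differ by an affine function exactly when their weights on the common edge agree. A function on the star of $v$ extends to a given point of $\partial X$ after subtracting a linear function with the same values on the normals at that point. So the real divisors which are affine on cells form the space
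$$Z=\Big\{(\varphi_v)\in\bigoplus_vN_v\ :\ w_{vv'}(\varphi_v)=w_{v'v}(\varphi_{v'})\text{ for all edges }vv'\Big\},$$
and the intersection form is the restriction of the sum of the local forms.

A real $1$-cochain $a$ on $X_f$ defines $\hat a=(a_v)\in\bigoplus N_v$ by $a_v(v'-v)=a_{vv'}$ and $a_v(u)=0$. Cocycles are the same as piecewise $1$-forms which are affine on cells. Those with $\hat a=0$ are the $1$-forms.

\begin{lemma}\label{lem:radical}
The radical of the form on $Z$ consists of the $\hat a$ with $a$ a cocycle.
\end{lemma}

\begin{proof}
For any $(\varphi_v)\in\bigoplus N_v$ we have
\begin{equation}\label{eq:adjoint}
\sum_v(a_v,\varphi_v)=\sum_{\{v,v'\}}a_{vv'}\big(w_{vv'}(\varphi_v)-w_{v'v}(\varphi_{v'})\big).
\end{equation}
Since the form on $\bigoplus N_v$ is non-degenerate, $Z^\perp$ is the space of all $\hat a$. The function $a_v-a_{v'}-a_{vv'}$ vanishes on the edge $vv'$ and on the adjacent half-strips. At the third node of a triangle $vv'v''$ it takes the value $-da(vv'v'')$. Substituting $\varphi=\hat a$ in (\ref{eq:adjoint}) therefore gives
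$$\sum_v(a_v,a_v)=-\sum_T\frac{da(T)^2}{A_T},$$
where $A_T$ is twice the area of the triangle $T$. If $\hat a\in Z\cap Z^\perp$, the left side is zero and so $da=0$. Conversely $\hat a\in Z$ for every cocycle.
\end{proof}

\begin{proposition}\label{prop:delta}
Let $\delta(X)=h_{0,1}(X)-h_{1,0}(X)$.
\begin{enumerate}
\item We have $\delta(X)\in\{0,1\}$, and the intersection form on real divisors has at most $1-\delta(X)$ positive eigenvalues.
\item A real divisor is numerically trivial if and only if it is the divisor of a piecewise $1$-form. If there is a non-zero convex such divisor, then $\delta(X)=1$.
\item If $X'\to X$ is a connected double cover, then $\delta(X')=\delta(X)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a subdivision as above, and choose $h_v\in N_v$ as in Lemma \ref{lem:local}. For a function $f$ on the nodes put
$$(\Delta f)_v=(h_v,(df)_v)=\sum_{v'}w_{vv'}(h_v)(f_{v'}-f_v).$$
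By the maximum principle, $\Delta f\geq0$ forces $f$ to be constant. Hence the $1$-forms inject into $H^1(X,\R)$. Also the image of $\Delta$ is a hyperplane meeting the non-negative orthant only at $0$, so its equation has positive coefficients. After rescaling the $h_v$ we may assume that this equation is $\sum_vy_v=0$. This is the counterpart of choosing a Gauduchon metric.

Put $D(\varphi)=\sum_v(h_v,\varphi_v)$ for $\varphi\in Z$. If $D(\varphi)=0$, there is an $f$ such that $\varphi_v+(df)_v$ is orthogonal to $h_v$ for every $v$. Lemmas \ref{lem:local} and \ref{lem:radical} then give $\varphi.\varphi\leq0$, with equality only if all $\varphi_v+(df)_v$ vanish. Applied to cocycles, this shows that the $1$-forms are exactly the kernel of $D$ on $H^1(X,\R)$. So $\delta(X)\leq1$, with equality if and only if $D$ is non-zero on the radical. The form is negative semi-definite on $\ker D$. When $\delta(X)=1$, the radical and $\ker D$ together span $Z$. This proves (1).

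The first sentence of (2) is Lemma \ref{lem:radical}. A non-zero convex divisor has $D(\varphi)>0$, since the weights of $h_v$ are positive and each $\varphi_v$ has a non-negative representative. This gives the second sentence.

For (3), pull back the subdivision and the $h_v$. The normalisation of the $h_v$ is preserved, and $D$ is invariant under the covering involution. So $D$ is non-zero on $H^1(X',\R)$ if and only if it is non-zero on the invariant part $H^1(X,\R)$.
\end{proof}

\section{Faces of a tropical surface}\label{sec:faces}

\subsection{Cutting along a convex divisor}

\begin{definition}
A \textbf{polygonal surface} $F$ is a compact connected surface with an integer affine atlas. The charts are open subsets of $\R^2$, of a half-plane, of a sector with angle less than $\pi$, or of $\R\times\T$, $[0,\infty)\times\T$ or $\T^2$. The boundary of $F$ consists of \textbf{finite sides} and \textbf{sides at infinity}. The apex of a sector is a \textbf{corner}. We require that the holonomy along a closed finite side without corners fixes its tangent vectors.
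\end{definition}

Finite sides may have irrational slopes. Write $F^o$ for the complement of the sides at infinity.

Let $\psi$ be a convex real divisor on $X$, put $\eta=\psi+\kappa$, and let $G$ be the set of points near which $\eta$ is not affine. Then $G$ contains $S(X)$, and equals it when $\psi=0$. Call the components of $G$ minus the peaks of $\eta$ \textbf{edges}. Call the pieces obtained by cutting $X$ along $G$ \textbf{faces}.

\begin{lemma}\label{lem:cut}
Near a point of an edge, $G$ is the central line of $L_k\times\R$ or $L_k\times\T$, in real affine coordinates if $k=2$. There $\eta$ has a representative which is a positive multiple of $r$ on each sheet. The faces are polygonal surfaces, whose corners are the points lying over peaks.
\end{lemma}

\begin{proof}
The first two assertions are clear off $S(X)$ and at $\partial X$, and vertices are peaks. At the origin of $L_k\times\R$ with $k\geq3$, choose a representative $\psi\geq0$ vanishing there. If it vanishes on the central line, then it is linear on each sheet by convexity. Otherwise we may assume it is positive on the half-line $x>0$. Then $\psi+\frac{k-2}{k}r-\epsilon x$ is positive away from the origin for small $\epsilon>0$, so the origin is a peak.

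At a peak, $\eta$ has a representative which is positive away from the peak and linear on each sector cut out by $G$. These sectors therefore have angle less than $\pi$. Finally, the non-zero vector $w_\rho(\eta)u_\rho$ is independent of the scaling of $u_\rho$ and is parallel along an edge. This gives the condition on closed sides.
\end{proof}

\subsection{Discs and annuli}
Let $\widetilde{SL}_2(\R)$ act on the real line of angles $\theta$, and put $\rot(g)=\lim g^n(\theta)/n\pi$. We use the inequalities of Milnor and Wood \cite{Wood},
$$|\rot(gh)-\rot(g)-\rot(h)|\leq1,\qquad|\rot(ghg^{-1}h^{-1})|\leq1.$$

Let $F$ be an oriented polygonal surface, and let $C$ be a boundary component, oriented with $F$ on its left. Push $C$ to a smooth curve in $F^o$, transverse to the normals near infinity, and develop it in the plane. Its tangent angle satisfies $\theta(s+1)=g_C\,\theta(s)$ for a lift $g_C$ of the linear holonomy. Put $\tau(C)=\rot(g_C)$.

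The function $\theta$ stays within $\pi$ of a step function $\bar\theta$ with the same equivariance. This records the direction of travel on a finite side, and the direction of the normal on a side at infinity. It increases by an angle in $(0,\pi)$ where two finite sides meet and where two sides at infinity meet. It is unchanged when a finite side arrives at infinity, and it increases by $\pi$ when a finite side returns from infinity. Hence $\tau(C)\geq0$, and $\tau(C)\geq1$ if $C$ has sides of both kinds.

\begin{lemma}\label{lem:MW}
An oriented polygonal surface with non-empty boundary is a disc with $\tau=2$, or an annulus with $\tau=0$ on both boundary components.
\end{lemma}

\begin{proof}
A nowhere vanishing vector field lifts the linear holonomy to a homomorphism $\varrho:\pi_1(F)\to\widetilde{SL}_2(\R)$. If $n_C$ is the winding number of the tangent of $C$ relative to the field, then $\tau(C)=2n_C+\rot\varrho(C)$. Moreover $\sum n_C=\chi(F)$. This settles the case of a disc. If $\chi(F)\leq0$, the inequalities above, applied to the defining relation of $\pi_1(F)$, give $|\sum\rot\varrho(C)|\leq-\chi(F)$. Thus $0\leq\sum\tau(C)\leq\chi(F)$.
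\end{proof}

\begin{lemma}\label{lem:disc}
If a polygonal surface $F$ has trivial holonomy, then $F^o$ is a convex polyhedron in $\R^2$. A disc without corners is a toric surface, a compactified half-plane or a compactified strip. In a disc with a corner, every finite side ends at a corner, and the sides at infinity form at most one chain, whose normals span an angle less than $\pi$.
\end{lemma}

\begin{proof}
The developing map $F^o\to\R^2$ is single-valued and proper. Any two points lie in one component of the preimage of a large ball. This component is compact, flat and locally convex, so a shortest path between the two points is a straight segment. Hence the developing map is injective with convex image. The remaining statements follow because the jumps of $\bar\theta$ add up to $2\pi$, and each return from infinity uses $\pi$.
\end{proof}

Now let $F$ be an annulus. Each boundary component is a closed finite side without corners, a \textbf{polygon} of finite sides with at least one corner, a \textbf{circle at infinity}, or a \textbf{cycle at infinity} passing through at least one origin of a chart $\T^2$.

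\begin{lemma}\label{lem:annulus}
In suitable real affine coordinates the holonomy $\gamma$ of an annulus $F$ is one of the following.
\begin{enumerate}
\item[(a)] $\gamma(x,y)=(x+\ell+ky,\,y)$. Then $F^o=(\R\times J)/\gamma$ for an interval $J$ on which $\ell+ky>0$. A finite end of $J$ gives a closed finite side. An infinite end gives a circle at infinity if $k=0$, and a cycle at infinity if $k\neq0$.
\item[(b)] $\gamma(x,y)=(x+2y+1,\,y+1)$. One boundary component is a circle at infinity with normal in the direction $(1,0)$. If the other is not a polygon, then $F^o=\R^2/\gamma$, and it is a circle at infinity with the opposite normal or a cycle at infinity.
\item[(c)] $\gamma(x,y)=(\lambda x,\,y/\lambda)$ with $\lambda>1$. One boundary component is a cycle at infinity. Either the other is also a cycle at infinity and $F^o=\{x>0\}/\gamma$, or it is a polygon and $F^o$ develops into the quadrant $x,y>0$.
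\end{enumerate}
\end{lemma}

\begin{proof}
Since $\tau=0$, the monotone function $\bar\theta$ is bounded on each boundary component, and its limits are fixed by $g_C$. So the linear part $A$ of $\gamma$ has positive real eigenvalues. For a polygon or a cycle, $A\neq1$ and all values of $\bar\theta$ lie strictly between two consecutive fixed directions of $A$. By Lemma \ref{lem:disc} we have $\gamma\neq1$. This gives the three normal forms. They preserve the functions $Q=y$, $Q=x-y^2$ and $Q=xy$ respectively, which therefore descend to $F^o$. We examine $Q$ near each kind of boundary component.

A closed finite side develops to an invariant line with fixed direction vector. It occurs only in case (a), as a level set of $Q$.

At a circle at infinity, $A$ fixes the normal $u$, and $\gamma$ acts on $\R^2/\R u$ by a non-zero translation. So either we are in case (a) with $k=0$ and $u$ not horizontal, or in case (b) with $u$ horizontal. In both cases $Q$ tends to $\pm\infty$, with the sign of $dQ(u)$.

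At a cycle at infinity, the normals lie in an open half-plane $\pm y>0$ in cases (a) and (b), and in an open quadrant in case (c). So $Q$ tends to $\pm\infty$, and in case (b) it tends to $-\infty$.

A polygon cannot occur in case (a), since $y$ would be both periodic and strictly monotone along it. In case (b) it develops to a graph $x=f(y)$, where $f$ is convex or concave and $f(y)-y^2$ is periodic. So $f$ is convex, and the field $(1,0)$ points into $F$. In case (c), both $x$ and $y$ are strictly monotone along it and are rescaled by $\gamma$, so we may assume both are positive. It is then the graph of a positive decreasing function on $(0,\infty)$, which cannot be concave. So it is convex, and the field $(x,y)$ points into $F$. In both cases $Q$ increases along an inward field.

Thus $Q$ is proper on $F^o$. For large $R$, the annulus $\{|Q|\leq R\}$ has a gradient-like field for $Q$ which is transverse to its boundary. The only possible critical points are saddles, and by the Poincar\'e--Hopf theorem there are none. So the field points inwards along one boundary component, where $Q$ attains its minimum, and outwards along the other.

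If one component is a polygon, it is the inward one, and $Q\to+\infty$ at the other. In case (c) it follows that $Q>0$ everywhere, so the developing map stays in one quadrant. If there is no polygon, $Q$ is a fibration by circles. The universal cover of each fibre develops bijectively onto an invariant line, parabola, branch of a hyperbola or open half-axis. This gives the stated descriptions of $F^o$. In case (a) the fibres have length $|\ell+ky|\neq0$.
\end{proof}

\subsection{Potentials on faces}

\begin{lemma}\label{lem:stein}
Let $F$ be a polygonal surface with a corner. Then every finite side ends at a corner. Moreover $F$ has a strictly convex potential which is represented by a single function outside a compact set $E_F$ disjoint from the finite sides.
\end{lemma}

\begin{proof}
If $F$ were not orientable, its double cover would be an annulus bounded by two polygons, contrary to Lemma \ref{lem:annulus}. So $F$ is a disc, or an annulus of type (b) or (c) with one polygon. The first assertion follows.

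For a disc without sides at infinity take $x^2+y^2$. For an annulus of type (b) take $-Q+e^{-Q}$, which has positive definite Hessian. Near the circle at infinity it has the representative $y^2+e^{y^2-x}$, which is continuous and strictly convex there.

In the remaining cases the consecutive normals $u_i$ turn positively and lie in an open half-plane. Choose covectors $m_i$ with $m_i-m_{i-1}=\det(u_i,\cdot)$. Then $m_j(u_i)\leq m_i(u_i)$, with equality only for $j=i-1,i$. Consider
$$f=\log\sum_je^{m_j}.$$
Assume the sum converges locally uniformly on $F^o$. Then $f-m_i$ extends continuously to the $i$-th side at infinity, with the strictly convex boundary value $\log(1+e^{m_{i-1}-m_i})$, and it exceeds this function at finite points. It also extends by $0$ to the point between sides $i$ and $i+1$, and is positive nearby. So $f$ defines a potential which is strictly convex at infinity. It is strictly convex on $F^o$ provided the $m_j$ are not collinear.

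For a disc with normals $u_0,\dots,u_k$, use $m_{-1},\dots,m_k$, translated so that $m_0(u_0)=m_k(u_k)=0$. Add one further general covector which is very negative on all the $u_i$. Then $f$ itself is continuous outside the union $E_F$ of the closed sides numbered $1,\dots,k-1$.

For an annulus of type (c), the normals lie in the open positive quadrant, and $u_{i+N}=Au_i$ after possibly inverting $A$. As $1$ is not an eigenvalue of $A$, we can translate the $m_i$ so that $m_{i+N}=m_i\circ A^{-1}$. For $p$ in the quadrant, $\det(u_j,p)\to\mp\infty$ as $j\to\pm\infty$, locally uniformly in $p$. So the series converges and $f$ is invariant under $\gamma$. For both types of annuli, $E_F$ is the boundary at infinity.
\end{proof}

\section{The classification}\label{sec:class}

\subsection{Surfaces with a vertex}

\begin{proposition}\label{prop:peak}
A tropical surface carrying a convex real divisor with a peak is K\"ahler. In particular, a surface with a vertex is K\"ahler.
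\end{proposition}

\begin{proof}
Let $\psi$ be the divisor, and define $\eta$ and $G$ as in Section \ref{sec:faces}. By Lemma \ref{lem:stein}, every edge bounding a face with a corner ends at a peak. Every face along such an edge has a corner in turn. Since $X$ is connected, all faces have corners and all edges end at peaks. We now modify $\eta$ near the peaks, the edges and the faces, in this order.

At a peak $p$, let $\eta_p$ be a representative vanishing at $p$ and positive elsewhere on a small compact neighbourhood $U_p$. Let $q_p\geq0$ be a strictly convex function there. For small $\epsilon$, the function $g_p=\epsilon(1+q_p)-\eta_p$ is positive at $p$ and negative on the frontier of $U_p$. The potential $\eta+g_p$ is strictly convex.

In each edge $e$ choose a compact arc $e'$, obtained by removing small end pieces whose closures lie in the sets $\{g_p>0\}$. It contains the point at infinity of $e$, if there is one. Charts continue along the arc. So it has a thin neighbourhood $U_e=\{r\leq r_0\}\times e'$ carrying a strictly convex function $q_e\geq0$ and the representative $\eta_e$ of Lemma \ref{lem:cut}. We take $r_0$ so small that the finite ends of $U_e$ lie in the sets $\{g_p>0\}$. For small $\epsilon'$, the function $g_e=\epsilon'(1+q_e)-\eta_e$ is positive on $e'$, negative where $r=r_0$, and smaller than $g_p$ at the finite ends.

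Let $g$ be the maximum of $0$, the $g_p$ and the $g_e$, each taken on its domain. Then $g$ is continuous, the open set $W=\{g>0\}$ contains $G$, and $\eta+g$ is strictly convex on $W$. We may assume that $\overline W$ misses all the sets $E_F$.

For a face $F$, let $f_F$ be the potential of Lemma \ref{lem:stein}. Choose a compact set $F'\subset F\setminus G$ whose interior contains $F\setminus W$. Add a constant to the function representing $f_F$ to make it positive on $F'\cap\overline W$. For small $\epsilon''$ we have $\epsilon''f_F<g$ on the frontier of $F'$. We also have $\epsilon''f_F>g$ on the frontier of $W$ in $F$. Recall that $\eta$ is the zero potential on $F\setminus G$. Use $\epsilon''f_F$ on $F\setminus W$, use $\max(g,\epsilon''f_F)$ on $F'\cap W$, and use $\eta+g$ outside the sets $F'$. These fit together to give a strictly convex potential on $X$.

The last statement follows from Lemma \ref{lem:kappa}.
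\end{proof}

Suppose now that $X$ has no vertex and that $S(X)\neq\emptyset$. Cut $X$ along $S(X)$. The edges are lines $\TP^1$ or circles, and no face has a corner. By Lemmas \ref{lem:MW}--\ref{lem:annulus}, a face along a line is a strip or a half-plane. A face along a circle is an annulus of type (a), or a M\"obius band covered by one. By connectedness, the edges are all lines or all circles. We call $X$ \textbf{ruled} in the first case and \textbf{elliptic} in the second.

In both cases the curves parallel to $S(X)$ are the fibres of a map $\pi:X\to\Gamma$ to a finite graph. A face of infinite width gives an \textbf{infinite end} of $\Gamma$, whose fibre lies in $\partial X$. For every other fibre $C$, locally the central line of $L_k\times\R$, let $\f_C$ be the convex real divisor which is $r/k$ near $C$ and zero elsewhere. It has weight $1$ along $C$.

\subsection{Ruled surfaces}

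\begin{proposition}\label{prop:ruled}
A ruled surface is K\"ahler.
\end{proposition}

\begin{proof}
Choose a finite point on each line of $S(X)$. Join these points by a segment across each strip. In each half-plane, continue by a ray in the direction of a normal transverse to the fibres. This gives a section of $\pi$ away from the infinite ends. The lattice distance from the section, measured along the fibres, defines a real divisor $\varphi$ on $X$ which is convex on each face. Near a line $C$ of $S(X)$ it has the form $|x-\sigma|$, where $|\sigma|$ is at most a constant times $r$. So $\varphi+N\sum_C\f_C$ is convex for large $N$, with a peak at each chosen point. Now apply Proposition \ref{prop:peak}.
\end{proof}

\subsection{Elliptic surfaces}
A neighbourhood of a fibre $C\subset X^o$ is the quotient of $\{r<\epsilon\}\subset L_k\times\R$ by an affine map $\gamma$. This map permutes the sheets and translates the central line by the length $\ell(C)$. An orbit of $m$ sheets gives nearby fibres $C'$ which cover $C$ with degree $m$. A \textbf{weighting} is a positive function $d$ on the fibres in $X^o$ such that $d(C')=m\,d(C)$ in every such situation. It is unique up to scale if it exists.

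\begin{definition}
An elliptic surface is of \textbf{Baumslag--Solitar type} if it has no weighting. It is \textbf{principal} if its fibres can be oriented coherently and $k=0$ in Lemma \ref{lem:annulus}(a) for all its faces.
\end{definition}

Let $a$ be a piecewise $1$-form which vanishes on the fibre direction. Its divisor has the form $\sum w_C\f_C$. For any weighting we have
\begin{equation}\label{eq:sum}
\sum_Cw_C\,d(C)=0.
\end{equation}
To see this, cut $X$ along $S(X)$, the cores of the M\"obius bands and the fibres where $a$ breaks. On each resulting annulus $a=c\,dy$, where $y$ is the lattice distance across the fibres. If the fibres of a bounded annulus have weighting $d$, its two ends contribute $cd$ and $-cd$ to the sum. On an annulus reaching infinity, $c=0$.

If $X$ is principal, then $\ell$ is a weighting, and the primitive fibre direction $\partial_x$ is globally defined. A \textbf{connection} is a piecewise $1$-form $\theta$ with $\theta(\partial_x)=1$. Connections exist. Near a fibre in $X^o$ a power of $\gamma$ is a translation, so we can average $dx$ to get a $1$-form. Near a circle at infinity we take the covector vanishing on the normal. These forms can be continued across the faces until they meet along fibres. If the divisor of $\theta$ is $\sum w_C\f_C$, the \textbf{Euler number} of $X$ is
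$$e(X)=\sum_Cw_C\,\ell(C).$$
By (\ref{eq:sum}) it does not depend on $\theta$.

For a real divisor $\varphi$ put $\deg_C\varphi=\varphi.\f_C$. This is the sum of the jumps in the slope of $\varphi$ along $C$. If $\tilde\varphi$ represents $\varphi$ on the universal cover of a neighbourhood of $C$, it is the $x$-slope of the affine function $\tilde\varphi\circ\gamma-\tilde\varphi$. Hence $\deg_{C'}\varphi=m\deg_C\varphi$. So either $\varphi$ has degree zero on all fibres, or its degrees form a weighting up to sign.

\begin{proposition}\label{prop:elliptic}
An elliptic surface $X$ has $\delta(X)=1$ if it is of Baumslag--Solitar type, or is principal with $e(X)\neq0$. Otherwise it is K\"ahler.
\end{proposition}

\begin{proof}
If there is no weighting, all degrees vanish. If $X$ is principal, then $\deg_C\varphi=s\,\ell(C)$ for a constant $s$. The divisor of a connection is numerically trivial, so $s\,e(X)=0$. Thus in both exceptional cases $\f_C$ is numerically trivial, and $\delta(X)=1$ by Proposition \ref{prop:delta}.

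Conversely, suppose that there is a weighting and that $\f_C$ is numerically trivial for a general fibre $C$. Then $\f_C$ is the divisor of a piecewise $1$-form $a$, and $|a(\partial_x)|$ is constant on $X^o$. By (\ref{eq:sum}) this constant is not zero. So $a$ orients the fibres. Its invariance under the holonomy of each face forces $k=0$. Hence $X$ is principal, and a multiple of $a$ is a connection showing that $e(X)\neq0$.

Outside the exceptional cases there is therefore a real divisor $\varphi$ with positive degree on every fibre in $X^o$. We first make it convex near each fibre, using tropical theta functions. Let $V_b$ be a small neighbourhood of $b\in\Gamma$. Let $\tilde\varphi$ represent $\varphi$ on the universal cover of $\pi^{-1}(V_b)\cap X^o$, whose deck group is generated by $\gamma$. The functions $\mu_n=\tilde\varphi\circ\gamma^n-\tilde\varphi$ are affine. Some power $\gamma^j$ translates every fibre along itself. Since the degrees are positive, $\mu_n(p)$ is a quadratic polynomial in $n$ with positive leading coefficient on each residue class modulo $j$. So
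$$\psi_b=\max_{n\in\Z}(-\mu_n)$$
is locally a maximum of finitely many affine functions. The difference $g_b=\psi_b-\tilde\varphi=-\min_n\tilde\varphi\circ\gamma^n$ is invariant. It is thus a piecewise affine function on $\pi^{-1}(V_b)\cap X^o$, and $\varphi+g_b$ is convex.

We need $\varphi+g_b$ to extend to $X$ when $b$ is an infinite end. At a circle at infinity, it suffices to choose $\tilde\varphi$ continuous up to the boundary. At a cycle at infinity, write $\gamma(x,y)=(x+ky,y)$ and $\mu_1=\alpha x+\beta y+c$, where $k,\alpha\neq0$. The function $\psi_b$ breaks along the lines $\mu_1\circ\gamma^n=0$, which project to a single ray. Adding $sx$ to $\tilde\varphi$ changes $\beta$ by $sk$, so we can make this ray parallel to a normal of the cycle. Then $\varphi+g_b$ extends as a convex real divisor.

Take a finite cover of $\Gamma$ by sets $V_b$, such that each infinite end lies in the closure of only one of them. After shrinking them, the $g_b$ are bounded on the overlaps. Choose piecewise affine functions $t_b$ on $V_b$ which vanish on smaller open sets still covering $\Gamma$, and which are very negative near the frontier of $V_b$. Then $g=\max_b(g_b+t_b\circ\pi)$ is a well-defined piecewise affine function on $X^o$. Let $\f$ be the sum of the $\f_C$ over the finite vertices of $\Gamma$ and the break points of the $t_b$. For large $N$ each $t_b\circ\pi+N\f$ is convex. Hence $\varphi+g+N\f$ is a convex real divisor on $X$.

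This divisor has positive degree on a general fibre $C$, so its restriction to $C$ has a break point. Adding $\f_C$ turns that point into a peak. By Proposition \ref{prop:peak}, $X$ is K\"ahler.
\end{proof}

\begin{example}\label{ex:BS}
Let $0<m<n$. Let $\sigma$ permute the rays of $L_{m+n}$ in two cycles, of lengths $m$ and $n$. Let $\lambda$ be the integer linear function with slope $1$ on one ray of the first cycle, slope $-1$ on one ray of the second, and slope $0$ on the others. Divide a neighbourhood of the central line of $L_{m+n}\times\R$ by
$$(z,x)\mapsto(\sigma z,\,x+1+\lambda(z)).$$
The quotient is a circle of length $1$ with two annuli attached, whose fibres have lengths $m+r$ and $n-r$. These are the two ends of the annulus
$$(\R\times[0,n-m])\big/\big((x,y)\sim(x+m+y,y)\big).$$
Gluing in this annulus gives a closed tropical surface. It is the presentation complex of $\langle a,t\mid ta^mt^{-1}=a^n\rangle$. A weighting would give $m=n$, so the surface is of Baumslag--Solitar type. It has $h_{0,1}=1$ and $h_{1,0}=0$.
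\end{example}

\subsection{Surfaces without branching}
Suppose that $S(X)=\emptyset$ and that $X$ is orientable. Then $X$ is a polygonal surface without finite sides.

If $X$ is closed, we use the classification of closed orientable integer affine surfaces \cite{Mis}, see also \cite{Koz}. Such a surface is the quotient of $\R^2$ either by a lattice of translations, or by a group generated by
$$(x,y)\mapsto(x+a,y),\qquad(x,y)\mapsto(x+ny+c,\,y+b),$$
with $a,b>0$ and $n\in\Z\setminus\{0\}$. In the first case $x^2+y^2$ is a strictly convex potential. In the second case $X$ is a \textbf{Kodaira surface}. Its only $1$-forms are the multiples of $dy$, so $h_{1,0}=1$ and $h_{0,1}=2$.

If $X$ is a disc, it is toric by Lemma \ref{lem:disc}. Then $\log\sum e^{m_j}$ is a strictly convex potential, where the $m_j$ are the vertices of a convex polygon with the given normals.

Otherwise $X$ is an annulus, and Lemma \ref{lem:annulus} leaves the following possibilities. The names follow the toric descriptions of the corresponding complex surfaces \cite{Oda}.

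\begin{center}
\small
\begin{tabular}{|l|l|l|}
\hline
$X$ & $X^o$ & boundary at infinity\\ \hline\hline
ruled over a circle & $\R^2/\gamma$, a translation or type (b) & two circles, opposite normals\\ \hline
Hopf & $\R^2/\gamma$, a translation & two circles, independent normals\\ \hline
parabolic Inoue & $\R^2/\gamma$, type (b) & a circle and a cycle\\ \hline
hyperbolic Inoue & $\{x>0\}/\gamma$, type (c) & two cycles\\ \hline
\end{tabular}
\end{center}

In the first row, cutting along one line parallel to the normals gives a strip, and the proof of Proposition \ref{prop:ruled} shows that $X$ is K\"ahler. In the other rows, a $1$-form is a constant covector vanishing on two independent normals. So $h_{1,0}=0$ and $h_{0,1}=1$.

\begin{proof}[Proof of Theorems \ref{thm:kahler} and \ref{thm:class}]
In Theorem \ref{thm:kahler}, (1) implies (2) by Lemma \ref{lem:approx} and (\ref{eq:peak}). Proposition \ref{prop:delta} shows that (2) implies (3). In particular, a surface with $\delta=1$ is not K\"ahler.

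The results of this section show that the classes (I)--(IV) exhaust all surfaces. They also show that each surface listed as K\"ahler in Theorem \ref{thm:class} is K\"ahler, and that each of the others has $\delta=1$, except that we have not yet treated the non-orientable surfaces of class (IV). Such a surface has the same $\delta$ as its orientable double cover, by Proposition \ref{prop:delta}. It is K\"ahler when the cover is, since a strictly convex potential can be averaged over the covering involution. This proves Theorem \ref{thm:class}. Every surface is thus either K\"ahler or has $\delta=1$, which completes the proof of Theorem \ref{thm:kahler}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:top}]
A surface of class (III) or (IV.b) is homotopy equivalent to a finite union of circles joined by annuli, attached by covering maps. This gives the first sentence, and Example \ref{ex:BS} gives the second.
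\end{proof}

As in complex geometry, the criterion is special to surfaces. The mapping torus of a hyperbolic automorphism of $\R^2/\Z^2$ is a tropical threefold with $h_{1,0}=h_{0,1}=1$. It is not K\"ahler, since a strictly convex potential would give an invariant quadratic form which is positive on $\Z^2\setminus\{0\}$. Also, a tropical modification can create vertices, and so can move a surface into class (I). We have not classified tropical surfaces up to modification according to $K_X$ itself. By Theorem \ref{thm:class}, what remains of that problem concerns K\"ahler surfaces.

\end{document}
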